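\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{otherth}{Theorem}
\renewcommand{\theotherth}{\Alph{otherth}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cp}{\overline{\mathbb{C}}_+}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Carleson measures for model spaces]{Carleson measures for model spaces\\ and the two weight Cauchy transform in $L^p$}
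\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the measures $\mu$ for which the model space $K^p_\theta$ embeds into $L^q(\mu)$, for an arbitrary inner function $\theta$ and all $1<p,q<\infty$. This problem of Cohn was solved for $p=q=2$ by Lacey, Sawyer, Shen, Uriarte-Tuero and Wick. We reduce it to a two weight inequality for the Cauchy transform, and characterize that inequality by testing on a tent space of sequences. As a consequence, the Hyt\"onen-Vuorinen conjecture on global quadratic testing for the Hilbert transform holds for measures without common point masses. The proof combines the Kahane-Khinchine inequalities, a factorization of tent space sequences, and a martingale adapted to the barycenters of the two measures.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathbb{C}_+$ be the upper half-plane and let $\theta$ be a nonconstant inner function on it. For $1<p<\infty$, the model space generated by $\theta$ is the subspace
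$$K^p_\theta=H^p\cap\theta\,\overline{H^p}$$
of the Hardy space $H^p$. We study the positive Radon measures $\mu$ on $\Cp$ that satisfy
\begin{equation}\label{emb}
\|f\|_{L^q(\mu)}\le C\|f\|_{H^p},\qquad f\in K^p_\theta .
\end{equation}
If $\mu$ charges the real line, we give meaning to the left side by assuming that each $f\in K^p_\theta$ has vertical limits $\mu$-almost everywhere. Then so does $\theta$, because $(\theta(z)-\theta(i))/(z-i)$ belongs to $K^p_\theta$.

The problem of describing these measures goes back to Cohn \cite{Co}. For one-component inner functions it was solved in \cite{Co,VT,Al}, and general sufficient conditions are due to Volberg and Treil \cite{VT} and to Baranov \cite{Ba}. Nazarov and Volberg \cite{NV} showed that testing \eqref{emb} on reproducing kernels is not enough in general. For $p=q=2$, Clark's theorem identifies $K^2_\theta$ with an $L^2$ space and turns \eqref{emb} into a two weight inequality for the Cauchy transform. That inequality was characterized by Lacey, Sawyer, Shen, Uriarte-Tuero and Wick \cite{LSSUW}, after the solution of the two weight problem for the Hilbert transform in $L^2$ \cite{LSSU,La,Hy}.

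The answer depends on the exponent, see \cite{Al}. Indeed, by \cite{BBK} and the recent papers of Looi \cite{Lo} and Ma \cite{Ma}, the spaces $K^1_{\theta^2}$ and $K^2_{\theta^2}$ have the same Carleson measures only when $\theta$ is one-component. To our knowledge, no characterization valid for every $\theta$ was available unless $p=q=2$. There are two obstacles. Clark's identification fails for $p\ne2$, and the two weight problem in $L^p$ is itself the subject of a conjecture of Hyt\"onen and Vuorinen \cite{HV}. Sawyer and Wick \cite{SW} proved that conjecture for $4/3<p<4$ and measures without common point masses, under an additional energy condition. Here we remove both obstacles.

To state the result we need some notation. The \emph{shadow} of $z=x+iy\in\Cp$ is the segment $[x-2y,x+2y]$. If $I$ is a bounded open interval with center $c_I$, its \emph{tent} $\wh I$ consists of the points whose shadow is contained in $I$. For a finite measure $\nu$ on $\Cp$, put
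$$\cC_\eps\nu(z)=\int\frac{d\nu(\zeta)}{z-\bar\zeta+i\eps}.$$
Let $\sigma$ and $\omega$ be positive Radon measures on $\Cp$, and define
$$\rho_I(z)=\frac{\sigma(\wh I)}{|I|+|z-c_I|},\qquad
\tau_{I,\eps}=\rho_I+\one_{\wh I}\,\big|\cC_\eps(\one_{\wh I}\,\sigma)\big|.$$
For a finitely supported sequence $\lambda=\{\lambda_I\}$ indexed by intervals, we use the tent space norms
$$\|\lambda\|_{T^p_2(\sigma)}=\Big\|\Big(\sum_I|\lambda_I|^2\one_{\wh I}\Big)^{1/2}\Big\|_{L^p(\sigma)},\qquad
\|\lambda\|_{T^p_\infty(\sigma)}=\Big\|\sup_I|\lambda_I|\one_{\wh I}\Big\|_{L^p(\sigma)}.$$
Let $\cT_{p,q}(\sigma,\omega)$ be the least constant $C$ such that
\begin{equation}\label{test}
\Big\|\Big(\sum_I|\lambda_I|^2\,\tau_{I,\eps}^2\Big)^{1/2}\Big\|_{L^q(\omega)}\le C\,\|\lambda\|_{T^p_2(\sigma)}
\end{equation}
for all such $\lambda$ and all $\eps>0$, and let
$$\cA_{p,q}(\sigma,\omega)=\sup_I\ \sigma(\wh I)^{1/p'}\Big(\int\frac{d\omega(z)}{(|I|+|z-c_I|)^q}\Big)^{1/q}.$$
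Adding the dual constants, we set
$$\cT(\sigma,\omega)=\cT_{p,q}(\sigma,\omega)+\cT_{q',p'}(\omega,\sigma),\qquad
\cA(\sigma,\omega)=\cA_{p,q}(\sigma,\omega)+\cA_{q',p'}(\omega,\sigma).$$
Finally, let $\sigma_\pm$ be Lebesgue measure on the set $E_\pm=\{t\in\R:|\theta(t)\pm1|<1/2\}$, and let $\mu_\pm$ be the restriction of $\mu$ to $\{\pm\re\theta\ge0\}$.

\begin{theorem}\label{main}
Let $1<p,q<\infty$, and let $\theta$ and $\mu$ be as above.
\begin{itemize}
\item[(1)] If $p<q$, then \eqref{emb} holds if and only if
$$\cA(\sigma_+,\mu_+)+\cA(\sigma_-,\mu_-)<\infty.$$
\item[(2)] If $p\ge q$, then \eqref{emb} holds if and only if
$$\cT(\sigma_+,\mu_+)+\cT(\sigma_-,\mu_-)<\infty.$$
\end{itemize}
In each case the displayed sum is comparable to the best constant in \eqref{emb}.
\end{theorem}

Theorem \ref{main} is deduced from the next result. Let $\cN(\sigma,\omega)$ be the supremum over $\eps>0$ of the norms of $f\mapsto\cC_\eps(f\sigma)$ from $L^p(\sigma)$ to $L^q(\omega)$, the operators being defined on bounded functions with compact support.

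\begin{theorem}\label{cauchy}
Let $1<p,q<\infty$, and let $\sigma,\omega$ be positive Radon measures on $\Cp$. Then $\cN(\sigma,\omega)\asymp\cT(\sigma,\omega)$. If $p<q$, then also $\cN(\sigma,\omega)\asymp\cA(\sigma,\omega)$.
\end{theorem}

When $p=q=2$, it is enough to check \eqref{test} on one interval at a time, and we obtain a condition of the same type as in \cite{LSSUW}. When $p=q\ne2$, testing on single intervals is known to be insufficient for two weight inequalities \cite{ALSU}. The case $p<q$ needs no cancellation and follows from known methods, so the substance of both theorems is the case $p\ge q$. Exponents $p\le1$ or $q\le1$ are not treated.

Parts of our argument resemble the method that Miihkinen, Pau, Per\"al\"a and Wang \cite{MPPW} used for Volterra operators. They apply the operator to Rademacher sums, read the outcome as an estimate for sequences, and exploit it through the factorization $T^p_2=T^p_\infty\cdot T^\infty_2$ and duality. The necessity of \eqref{test} also follows from Rademacher sums, and Proposition \ref{factor} is an analogue of that factorization which can be used with two unrelated measures. The splitting of a bilinear form into paraproduct and stopping terms is due to Nazarov, Treil and Volberg (see \cite{Vo}), and the use of the monotonicity of the kernel comes from \cite{LSSU,LSSUW}. The further ingredient is a tree of intervals that accumulate at the barycenters of the two measures. On this tree the stopping terms decay geometrically at every point (Lemma \ref{decay}), so no energy condition is needed.

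Section 2 lists the known results that we use. Section 3 reduces Theorem \ref{main} to Theorem \ref{cauchy} and proves the necessity of the conditions. Their sufficiency is shown in Section 4 for $\cA$ and in Section 5 for $\cT$. The Hilbert transform is discussed in Section 6.

Throughout, $p'=p/(p-1)$. The constants implicit in $\lesssim$ and $\asymp$ depend only on $p$ and $q$. We write $z=x+iy$, $\zeta=\xi+i\eta$ and $\kappa(z,\zeta)=1/(z-\bar\zeta)$. For a sequence of functions we abbreviate $\|\{f_j\}\|_{L^r(\nu;\ell^2)}=\|(\sum_j|f_j|^2)^{1/2}\|_{L^r(\nu)}$. Since $\overline{\kappa(z,\zeta)}=-\kappa(\zeta,z)$, the two weight problem is symmetric under the exchange of $(\sigma,p)$ and $(\omega,q')$.

\section{Preliminaries}

\subsection{Tents and dyadic systems}

Tents over nested intervals are nested, tents over disjoint intervals are disjoint, and $\wh I$ has diameter $|I|$. If $A\subset J$ are intervals, then
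\begin{equation}\label{sep}
|z-\bar\zeta|=|\zeta-\bar z|\ge\tfrac13\dist(A,\partial J),\qquad \zeta\in\wh A,\quad z\notin\wh J.
\end{equation}
Indeed, the shadow of $z$ contains a point outside $J$, so $\dist(A,\partial J)\le|x-\xi|+2y$.

We fix the three shifted dyadic systems
$$\mathcal D^s=\big\{2^{-k}\big((0,1)+m+(-1)^ks/3\big):k,m\in\mathbb Z\big\},\qquad s=0,1,2.$$
As is well known, each bounded open interval is contained in an interval from one of these systems that is at most six times as long.

\subsection{Kahane-Khinchine inequalities}

The next statement follows by applying $S$ to the Rademacher sums $\sum_jr_j(t)f_j$ and using the inequalities of Kahane and Khinchine.

\begin{otherth}\label{KK}
If $S:L^p(\sigma)\to L^q(\omega)$ is a bounded linear operator, then
$$\|\{Sf_j\}\|_{L^q(\omega;\ell^2)}\lesssim\|S\|\,\|\{f_j\}\|_{L^p(\sigma;\ell^2)}.$$
\end{otherth}

\subsection{Martingale inequalities}

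Consider finitely many generations of open intervals. We assume that the intervals of one generation are pairwise disjoint, that each interval of generation $n+1$ lies in one of generation $n$, and that the last generation is empty. Given a Radon measure $\nu$, let $\langle f\rangle_I$ be the $\nu$-average of $f$ over $\wh I$. Define $\mathbb E_nf$ to be $\langle f\rangle_I$ on each tent $\wh I$ of generation $n$, and to be $f$ elsewhere. These are the conditional expectations of a filtration, and the last one is the identity. Put $Mf=\max_n\mathbb E_n|f|$. The following inequalities of Doob, Fefferman-Stein and Burkholder can be found in \cite[Chapters 3 and 4]{HNVW}.

\begin{otherth}\label{mart}
Let $1<r<\infty$. With constants depending only on $r$,
$$\|\{Mf_j\}\|_{L^r(\nu;\ell^2)}\lesssim\|\{f_j\}\|_{L^r(\nu;\ell^2)},\qquad
\|\{\mathbb E_{n+1}f-\mathbb E_nf\}\|_{L^r(\nu;\ell^2)}\lesssim\|f\|_{L^r(\nu)}.$$
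If $v_n=\mathbb E_nv_n$ and $|v_n|\le1$, then $\|\sum_nv_n(\mathbb E_{n+1}f-\mathbb E_nf)\|_{L^r(\nu)}\lesssim\|f\|_{L^r(\nu)}$.
\end{otherth}

\subsection{Positive dyadic operators}

The following theorem from \cite{LSU} is needed only in Section 4.

\begin{otherth}\label{pos}
Let $1<p\le q<\infty$. Let $Q$ run over a system of dyadic squares in the plane, and let $s_Q\ge0$. Suppose that for every square $R$ of the system
$$\Big\|\sum_{Q\subset R}s_Q\sigma(Q)\one_Q\Big\|_{L^q(\omega)}\le C\sigma(R)^{1/p},\qquad
\Big\|\sum_{Q\subset R}s_Q\omega(Q)\one_Q\Big\|_{L^{p'}(\sigma)}\le C\omega(R)^{1/q'}.$$
Then $f\mapsto\sum_Qs_Q\one_Q\int_Qf\,d\sigma$ maps $L^p(\sigma)$ to $L^q(\omega)$ with norm $\lesssim C$.
\end{otherth}

\section{Lemmas on reduction}

The first lemma shows that Theorem \ref{cauchy} implies Theorem \ref{main}. In place of one Clark measure it uses an average of Clark measures, in the spirit of Aleksandrov's disintegration formula. The regularization by exponentials follows Liaw and Treil \cite{LT}.

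\begin{lemma}\label{model}
The best constant $\mathcal E$ in \eqref{emb} satisfies $\mathcal E\asymp\cN(\sigma_+,\mu_+)+\cN(\sigma_-,\mu_-)$.
\end{lemma}

\begin{proof}
Replacing $\theta$ by $-\theta$ exchanges the signs, so we only consider the sign $+$. By the M. Riesz theorem,
$$P_\theta g(z)=\frac1{2\pi i}\int_\R\frac{1-\theta(z)\overline{\theta(t)}}{t-z}\,g(t)\,dt$$
is a projection of $L^p(\R)$ onto $K^p_\theta$ with norm $\lesssim1$. It annihilates $\theta H^p$ and $\overline{H^p}$.

Fix a smooth function $\psi$ on the unit circle, with mean one and with support in $\{w:|w+1|<1/2\}$. Let $f\in K^p_\theta$. For $k\ge1$ we have $\theta^kf\in\theta H^p$ and $\bar\theta^kf\in\overline{H^p}$. Expanding $\psi$ in its Fourier series, we get $f=P_\theta g$ with $g=\psi(\theta)f$. As $g$ vanishes outside $E_+$,
$$|f(z+i\eps)|\le|\cC_\eps(g\sigma_+)(z)|+|\cC_\eps(\bar\theta g\sigma_+)(z)|.$$
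Fatou's lemma gives $\|f\|_{L^q(\mu_+)}\lesssim\cN(\sigma_+,\mu_+)\|f\|_{H^p}$. Since $\mu\le\mu_++\mu_-$, this proves one inequality.

For the other one, let $g$ be bounded with compact support and let $s>0$. Then
$$P_\theta g(z)-e^{isz}P_\theta(e^{-is\,\cdot}g)(z)
=\frac1{2\pi i}\int_\R\big(1-\theta(z)\overline{\theta(t)}\big)\frac{1-e^{is(z-t)}}{t-z}\,g(t)\,dt$$
in $\mathbb C_+$, and hence $\mu$-almost everywhere. The left side has $L^q(\mu)$ norm $\lesssim\mathcal E\|g\|_{L^p}$. We average over $s$ by means of the formula
\begin{equation}\label{avg}
\int_0^\infty\eps e^{-\eps s}(1-e^{isu})\,ds=\frac u{u+i\eps},\qquad\im u\ge0.
\end{equation}
It follows that the operator $S_\eps$ with kernel $(1-\theta(z)\overline{\theta(t)})/(z-t+i\eps)$ maps $L^p(\R)$ to $L^q(\mu)$ with norm $\lesssim\mathcal E$. If $t\in E_+$ and $\re\theta(z)\ge0$, then $|1+\theta(t)|<1/2$, $|1+\theta(z)|\ge1$, and
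$$\frac1{1-\theta(z)\overline{\theta(t)}}=-\theta(t)\sum_{k\ge0}\frac{(1+\theta(t))^k}{(1+\theta(z))^{k+1}}.$$
Therefore, $\mu_+$-almost everywhere,
$$|\cC_\eps(g\sigma_+)|\le\sum_{k\ge0}\big|S_\eps\big(\theta(1+\theta)^k\one_{E_+}g\big)\big|.$$
Summing the geometric series of norms, we get $\cN(\sigma_+,\mu_+)\lesssim\mathcal E$.
\end{proof}

Next comes the necessity part of Theorem \ref{cauchy}. The use of a Blaschke factor is a device of Nazarov, Treil and Volberg \cite{Vo}.

\begin{lemma}\label{nec}
We have $\cA(\sigma,\omega)\le\cT(\sigma,\omega)\lesssim\cN(\sigma,\omega)$.
\end{lemma}

\begin{proof}
The first inequality is \eqref{test} for a single interval. For the second, by symmetry it is enough to prove \eqref{test} with $C\lesssim\cN(\sigma,\omega)$. Theorem \ref{KK}, applied to the functions $\lambda_I\one_{\wh I}$, handles the second summand of $\tau_{I,\eps}$.

To handle $\rho_I$, put $w=c_I+i|I|$ and $b_I(z)=(z-w)/(z-\bar w)$. Then $|b_I|\le1$ on $\Cp$ and
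\begin{equation}\label{bl}
\kappa(z,\zeta)\big(1-b_I(z)\overline{b_I(\zeta)}\big)=\frac{-2i|I|}{(z-\bar w)(\bar\zeta-w)}.
\end{equation}
Choose $\eps$ smaller than the lengths of all intervals in the support of $\lambda$, and use \eqref{bl} at the points $z+i\eps/2$ and $\zeta+i\eps/2$. With $\tilde b_I=b_I(\cdot+i\eps/2)$ and $f_I(\zeta)=\one_{\wh I}(\zeta)(\bar\zeta-i\eps/2-w)/|I|$, we get
$$\Big|\cC_\eps(f_I\sigma)(z)-\tilde b_I(z)\,\cC_\eps\big(\overline{\tilde b_I}f_I\sigma\big)(z)\Big|=\frac{2\sigma(\wh I)}{|z+i\eps/2-\bar w|}\ge\rho_I(z).$$
Since $|f_I|\le3\cdot\one_{\wh I}$, two more applications of Theorem \ref{KK} finish the proof.
\end{proof}

The last lemma of this section allows us to move both measures away from the line.

\begin{lemma}\label{lift}
Let $\delta>0$, and let $\sigma',\omega'$ be the translates of $\sigma,\omega$ by $i\delta$. Then $\cC_0$ has the same norm for the pair $(\sigma',\omega')$ as $\cC_{2\delta}$ has for $(\sigma,\omega)$. Moreover, $\cA(\sigma',\omega')\le\cA(\sigma,\omega)$, and the pair $(\sigma',\omega')$ satisfies \eqref{test} and its dual with $\eps=0$ and $C=\cT(\sigma,\omega)$.
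\end{lemma}

\begin{proof}
The first claim holds because $\kappa(z+i\delta,\zeta+i\delta)=1/(z-\bar\zeta+2i\delta)$. For $I=(a,b)$, let $I'=(a+2\delta,b-2\delta)$. Then $z+i\delta\in\wh I$ if and only if $z\in\wh{I'}$, and
$$|I|+|z+i\delta-c_I|\ge|I'|+|z-c_{I'}|.$$
Intervals with $I'$ empty contribute nothing. So each condition for the new pair and the intervals $I$ follows from the same condition for the old pair and the intervals $I'$.
\end{proof}

In Sections 4 and 5 we therefore assume that $\sigma$ and $\omega$ are carried by $\{y\ge\delta\}$ for some $\delta>0$, and we write $\cC=\cC_0$ and $\tau_I=\tau_{I,0}$. We have to bound the form
$$B(f,g)=\iint\kappa(z,\zeta)f(\zeta)g(z)\,d\sigma(\zeta)\,d\omega(z)$$
on $L^p(\sigma)\times L^{q'}(\omega)$, for bounded $f,g$ with compact support and independently of $\delta$.

\section{The case $p<q$}

Here even the kernel $|\kappa|$ defines a bounded operator. The same phenomenon is known for fractional integrals from the work of Gabidzashvili and Kokilashvili \cite{GK}.

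\begin{theorem}\label{small}
If $p<q$, then $|B(f,g)|\lesssim\cA(\sigma,\omega)\|f\|_{L^p(\sigma)}\|g\|_{L^{q'}(\omega)}$.
\end{theorem}

\begin{proof}
For $J=(a,b)$, let $Q_J=[a,b)\times[0,|J|)$. Any two points $z,\zeta$ in $\{y\ge\delta\}$ lie in a common square $Q_J$, with $J$ in some $\mathcal D^s$ and $|J|\lesssim|z-\bar\zeta|$. Hence
$$|\kappa(z,\zeta)|\lesssim\sum_{s=0}^2\sum_{J\in\mathcal D^s}|J|^{-1}\one_{Q_J}(z)\one_{Q_J}(\zeta).$$
By symmetry it is enough to check the first hypothesis of Theorem \ref{pos}, for a fixed $s$ and for $R=Q_I$ with $I\in\mathcal D^s$ and $m=\sigma(Q_I)>0$.

For $n\ge0$, consider the intervals $J\subset I$ of $\mathcal D^s$ with $2^{-n-1}m<\sigma(Q_J)\le2^{-n}m$. At most $2^{n+1}$ of them are maximal. Those contained in one maximal interval form a chain, since two disjoint ones would have too much mass. The chain is finite; call its smallest member $J_0$. Then
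$$\sum_{J\text{ in the chain}}\frac{\sigma(Q_J)}{|J|}\one_{Q_J}(z)\lesssim\frac{\sigma(Q_{J_0})}{|J_0|+|z-c_{J_0}|}.$$
Since $Q_{J_0}\subset\wh{6J_0}$, the right side has $L^q(\omega)$ norm $\lesssim\cA(\sigma,\omega)(2^{-n}m)^{1/p}$. For fixed $n$, the sums over different chains have disjoint supports. Thus the full sum has norm
$$\lesssim\cA(\sigma,\omega)\sum_{n\ge0}2^{n/q}(2^{-n}m)^{1/p}\lesssim\cA(\sigma,\omega)\,m^{1/p}.\qedhere$$
\end{proof}

\section{The case $p\ge q$}

The arguments of this section are valid for all $1<p,q<\infty$. We assume that \eqref{test} and its dual hold with $\eps=0$ and a constant $\cT$. The same interval may occur several times in \eqref{test}, since its coefficients can be merged. We begin with a vector-valued version of Muckenhoupt's Hardy inequality \cite{Mu}.

\begin{lemma}\label{hardy}
For any points $c_j\in\R$ and any functions $f_j,g_j\ge0$,
$$\sum_j\iint\frac{f_j(\zeta)g_j(z)}{|z-c_j|+|\zeta-c_j|}\,d\sigma(\zeta)\,d\omega(z)
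\lesssim\cT\,\|\{f_j\}\|_{L^p(\sigma;\ell^2)}\|\{g_j\}\|_{L^{q'}(\omega;\ell^2)}.$$
\end{lemma}

\begin{proof}
We may assume that there are finitely many $j$ and that the functions are bounded with compact support. By symmetry, it suffices to treat the region $|\zeta-c_j|\le|z-c_j|$. The half-disc $\{\zeta\in\Cp:|\zeta-c_j|\le|z-c_j|\}$ lies in a tent $\wh I$, with $I$ in some $\mathcal D^s$ and $|I|\lesssim|z-c_j|$. So it is enough to show, for fixed $s$ and $L<\infty$, that the functions
$$h_j(z)=\sup\Big\{\frac1{|I|+|z-c_I|}\int_{\wh I}f_j\,d\sigma:\ c_j\in I\in\mathcal D^s,\ |I|\le L\Big\}$$
satisfy $\|\{h_j\}\|_{L^q(\omega;\ell^2)}\lesssim\cT\|\{f_j\}\|_{L^p(\sigma;\ell^2)}$.

For fixed $j$, the intervals in this supremum with $\sigma(\wh I)>0$ form a finite chain. Sort them into groups by the condition $2^{n-1}<\sigma(\wh I)\le2^n$. Let $I_{j,n}$ be the largest and $J_{j,n}$ the smallest member of a nonempty group. The quantity $|I|+|z-c_I|$ increases with $I$, so
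$$h_j\le2\max_n\,\langle f_j\rangle_{I_{j,n}}\,\rho_{J_{j,n}}.$$
By \eqref{test} and the inclusion $J_{j,n}\subset I_{j,n}$,
$$\|\{h_j\}\|_{L^q(\omega;\ell^2)}\le2\cT\,\big\|\big\{\langle f_j\rangle_{I_{j,n}}\one_{\wh I_{j,n}}\big\}_{j,n}\big\|_{L^p(\sigma;\ell^2)}.$$
The set $W_{j,n}=\wh I_{j,n}\setminus\bigcup_{m\le n-2}\wh I_{j,m}$ carries at least half of the mass of $\wh I_{j,n}$, so that $\one_{\wh I_{j,n}}\le2M\one_{W_{j,n}}$. For fixed $j$, no point lies in more than two of the sets $W_{j,n}$. Using Theorem \ref{mart} twice, we bound the last norm by a constant times
$$\big\|\big\{\langle f_j\rangle_{I_{j,n}}\one_{W_{j,n}}\big\}_{j,n}\big\|_{L^p(\sigma;\ell^2)}
\lesssim\|\{Mf_j\}\|_{L^p(\sigma;\ell^2)}\lesssim\|\{f_j\}\|_{L^p(\sigma;\ell^2)}.\qedhere$$
\end{proof}

We now construct the tree $\cG$. Its root is any interval $G_0$ whose tent contains the supports of the functions $f$ and $g$ under consideration. Given $G\in\cG$, let $x_G^\sigma$ and $x_G^\omega$ be the averages of $\re z$ over $\wh G$ with respect to $\sigma$ and $\omega$. If one of the masses is zero, we use $c_G$ instead of that average. Put
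$$Z_G=\partial G\cup\{x_G^\sigma,x_G^\omega\}.$$
Cut each component $(a,b)$ of $G\setminus Z_G$ at the points $a+2^{-k}(b-a)$ and $b-2^{-k}(b-a)$, $k\ge1$. The \emph{children} of $G$ are the resulting open intervals of length greater than $4\delta$. Tents over the shorter intervals do not meet $\{y\ge\delta\}$.

Each child $J$ satisfies $|J|=\dist(J,Z_G)$ and $|J|\le|G|/4$. Hence $\cG$ is finite, and
\begin{equation}\label{depth}
|A|\le4^{1-k}\dist(A,Z_G)\qquad\text{if $A$ lies $k\ge1$ generations below $G$.}
\end{equation}
The parent of $I$ is denoted by $I^*$.

We apply Section 2.3 to the generations of $\cG$, using $\sigma$ for functions of $\zeta$ and $\omega$ for functions of $z$. Over a tent of mass zero, the average is defined to be that of the parent, or zero at the root. For $G$ of generation $n$ and $k\ge0$, put
$$\Delta_G^kf=\one_{\wh G}(\mathbb E_{n+k+1}f-\mathbb E_{n+k}f),\qquad \Delta_G=\Delta_G^0,\qquad P_Gf=\one_{\wh G}(f-\langle f\rangle_G).$$
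Then $\Delta_G^k$ is the sum of the $\Delta_A$ over all $A$ lying $k$ generations below $G$, and $P_G=\sum_{k\ge0}\Delta_G^k$. Each $A$ has at most one ancestor $k$ generations above it, so Theorem \ref{mart} gives, uniformly in $k$,
\begin{equation}\label{sq}
\|\{\Delta_G^kf\}_G\|_{L^p(\sigma;\ell^2)}\lesssim\|f\|_{L^p(\sigma)},\qquad
\|\{\Delta_G^kg\}_G\|_{L^{q'}(\omega;\ell^2)}\lesssim\|g\|_{L^{q'}(\omega)}.
\end{equation}

Let $S_G$ be the set of pairs $(z,\zeta)\in\wh G\times\wh G$ with $y,\eta\ge\delta$ that do not lie in $\wh J\times\wh J$ for any child $J$ of $G$. Let $B_G$ be the form $B$ with the integration restricted to $S_G$.

\begin{lemma}\label{off}
We have $\sum_{G\in\cG}|B_G(P_Gf,P_Gg)|\lesssim\cT\,\|f\|_{L^p(\sigma)}\|g\|_{L^{q'}(\omega)}$.
\end{lemma}

\begin{proof}
Put $\Lambda_G(u,v)=\iint_{S_G}|\kappa(z,\zeta)u(\zeta)v(z)|\,d\sigma\,d\omega$. We first show that
\begin{equation}\label{step}
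\sum_G\Lambda_G(u_G,v_G)\lesssim\cT\,\|\{u_G\}\|_{L^p(\sigma;\ell^2)}\|\{v_G\}\|_{L^{q'}(\omega;\ell^2)}
\end{equation}
for arbitrary functions $u_G,v_G$. Fix $G$. For each cut point $e$ of $G$, let $N_e$ be the disc with center $e$ and radius $\dist(e,Z_G)/2$. The cut points form at most six sequences, along each of which $\dist(e,Z_G)$ is halved at every step. Since $\dist(\cdot,Z_G)\asymp\dist(e,Z_G)$ on $N_e$, these discs have bounded overlap.

Let $(z,\zeta)\in S_G$ and $d=|z-\bar\zeta|$. The segment $[x-3d,x+3d]$ contains the shadows of both points. It must therefore contain a point $e$ that is a cut point or belongs to $Z_G$, for otherwise $z$ and $\zeta$ would lie in the tent of one child. We have $|z-e|\le4d$ and $|\zeta-e|\le5d$. Unless $e$ is a cut point and $z,\zeta\in N_e$, it follows that $\dist(e,Z_G)\le10d$. Consequently, on $S_G$,
$$|\kappa(z,\zeta)|\lesssim\sum_{c\in Z_G}\frac1{|z-c|+|\zeta-c|}+\sum_e\frac{\one_{N_e}(z)\one_{N_e}(\zeta)}{|z-e|+|\zeta-e|}.$$
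Now \eqref{step} follows from Lemma \ref{hardy} and the bounded overlap.

Next, let $A$ lie $k\ge2$ generations below $G$, inside the child $J$ of $G$. For $\zeta\in\wh A$, the $z$-integration in $B_G$ is over $\wh G\setminus\wh J$. For such $z$ and $\zeta$, \eqref{sep} and \eqref{depth}, the latter applied with $J$ in place of $G$, give
$$|\kappa(z,\zeta)-\kappa(z,c_A)|=|\kappa(z,\zeta)|\,\frac{|\zeta-c_A|}{|z-c_A|}\lesssim4^{-k}|\kappa(z,\zeta)|.$$
As $\Delta_Af$ has $\sigma$-integral zero, we get $|B_G(\Delta_G^kf,v)|\lesssim4^{-k}\Lambda_G(\Delta_G^kf,v)$ for every $v$. For $k=0,1$ this is trivial. The same argument applies in the other variable, and the geometric mean of the two bounds is
$$|B_G(\Delta_G^kf,\Delta_G^lg)|\lesssim2^{-k-l}\Lambda_G(\Delta_G^kf,\Delta_G^lg).$$
It remains to sum over $G$, using \eqref{step} and \eqref{sq}, and then over $k$ and $l$.
\end{proof}

The barycenters were put into $Z_G$ for the sake of the following lemma.

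\begin{lemma}\label{decay}
Let $I\in\cG$, let $\nu$ be a finite positive measure on $\{\eta\ge\delta\}\setminus\wh I$, and let $\varphi=\cC\nu$. Then, $\omega$-almost everywhere,
$$|\Delta_I^k\varphi|\lesssim4^{-k}M(\one_{\wh I}\,\varphi),\qquad k\ge0.$$
\end{lemma}

\begin{proof}
The cases $k=0,1$ are trivial. Let $J$ be a child of $I$ with $\omega(\wh J)>0$, and let $z,z'\in\wh J$. For $\zeta\notin\wh I$, \eqref{sep} gives $|z-\bar\zeta|\ge|J|/3$. Hence $|\kappa(z,\zeta)|\asymp|\kappa(c_J,\zeta)|$, and likewise for $z'$. Put $U=\int|\kappa(c_J,\zeta)|^2d\nu(\zeta)$. The identity
\begin{equation}\label{diff}
\varphi(z')-\varphi(z)=(z-z')\int\kappa(z,\zeta)\kappa(z',\zeta)\,d\nu(\zeta)
\end{equation}
shows that $|\varphi(z)-\varphi(z')|\lesssim U|z-z'|$. We claim that, conversely,
\begin{equation}\label{rev}
U|z-z'|\lesssim|\varphi(z)|+|\varphi(z')|.
\end{equation}

Write $\nu=\nu_1+\nu_2$, where $\nu_1$ is the restriction of $\nu$ to the points whose shadow meets $J$. Such a shadow also meets the complement of $I$, so $4\eta\ge|J|$. Since $-\im\kappa(z,\zeta)=(y+\eta)|\kappa(z,\zeta)|^2$ is nonnegative for all $\zeta$, we obtain
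\begin{equation}\label{steep}
|J|\int|\kappa(z,\zeta)|^2d\nu_1(\zeta)\le4|\im\varphi(z)|.
\end{equation}
If the shadow of $\zeta$ misses $J$, then $x-\xi$ and $x'-\xi$ have the same sign, $|x-\xi|\ge2(y+\eta)$ and $|x'-\xi|\ge2(y'+\eta)$. So the argument of $\kappa(z,\zeta)\kappa(z',\zeta)$ is at most $2\arctan\frac12$ in absolute value, and the real part of this product is at least $3/5$ of its modulus. By \eqref{diff},
$$\tfrac35|z-z'|\int|\kappa(z,\zeta)\kappa(z',\zeta)|\,d\nu_2\le|\varphi(z)-\varphi(z')|+|J|\int|\kappa(z,\zeta)\kappa(z',\zeta)|\,d\nu_1.$$
Together with \eqref{steep}, this proves \eqref{rev}.

Average \eqref{rev} over $z'\in\wh J$ with respect to $\omega$. The average of $|z-z'|$ is at least $|x-x_J^\omega|$, so
$$U|x-x_J^\omega|\lesssim|\varphi(z)|+\langle|\varphi|\rangle_J\le2M(\one_{\wh I}\,\varphi)(z).$$
Finally, let $A\subset J$ lie $k\ge2$ generations below $I$, and let $z\in\wh A$. Then $|\Delta_A\varphi(z)|$ is at most the oscillation of $\varphi$ on $\wh A$, which is $\lesssim U|A|$. By \eqref{depth} applied to $J$, we have $|A|\le4^{2-k}|x-x_J^\omega|$. The lemma follows.
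\end{proof}

The next proposition is our substitute for the factorization $T^p_2=T^p_\infty\cdot T^\infty_2$ of \cite{CV,MPPW}, and it is close to the atomic decomposition in \cite{CMS}. The bound for the second factor holds at every point. It can therefore be integrated against $\omega$, although the norms are taken with respect to $\sigma$.

If $\alpha=\{\alpha_I\}_{I\in\cG}$ is nondecreasing from parent to child, we let $\pi I$ be the largest $F\in\cG$ with $F\supset I$ and $\alpha_F=\alpha_I$. We put $\cF=\{\pi I:I\in\cG\}$.

\begin{proposition}\label{factor}
Let $\lambda$ and $\gamma$ be sequences indexed by $\cG$. There is a factorization $\lambda_I=\alpha_I\beta_I$, where $\alpha$ is nondecreasing from parent to child and $\alpha_I\ge|\gamma_I|$, such that
$$\sum_{I:\ \pi I=F}|\beta_I|^2\one_{\wh I}\le1\quad\text{on }\Cp,\qquad F\in\cF,$$
and
$$\|\{\alpha_F\}_{F\in\cF}\|_{T^p_2(\sigma)}\lesssim\|\alpha\|_{T^p_\infty(\sigma)}\lesssim\|\lambda\|_{T^p_2(\sigma)}+\|\gamma\|_{T^p_\infty(\sigma)}.$$
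\end{proposition}

\begin{proof}
Let $s_I$ be the larger of $(\sum_{A\supset I}|\lambda_A|^2)^{1/2}$ and $\max_{A\supset I}|\gamma_A|$. Let $\alpha_I$ be the least integer power of $2$ with $\alpha_I\ge s_I$, and let $\beta_I=\lambda_I/\alpha_I$. If $s_I=0$, take $\alpha_I=\beta_I=0$. The bound for $\|\alpha\|_{T^p_\infty(\sigma)}$ follows from $\alpha_I\le2s_I$.

Fix a point $z$. The numbers $\alpha_F$ with $F\in\cF$ and $z\in\wh F$ are distinct, so the sum of their squares is at most $4/3$ times the largest square. This gives the bound for $\{\alpha_F\}$. The intervals $I$ with $\pi I=F$ and $z\in\wh I$ form a chain. If $J$ is its smallest member, then the sum of $|\lambda_I|^2$ over the chain is at most $s_J^2\le\alpha_F^2$. This gives the bound for $\beta$.
\end{proof}

\begin{theorem}\label{big}
For all $1<p,q<\infty$, we have $|B(f,g)|\lesssim\cT\,\|f\|_{L^p(\sigma)}\|g\|_{L^{q'}(\omega)}$.
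\end{theorem}

\begin{proof}
If $f$ or $g$ is constant on $\wh G_0$, the estimate follows from \eqref{test} or its dual for the single interval $G_0$. So we may assume that $\langle f\rangle_{G_0}=\langle g\rangle_{G_0}=0$ and that $f$ and $g$ have norm one. For $I\ne G_0$, put
$$d_I=\langle f\rangle_I-\langle f\rangle_{I^*},\qquad e_I=\langle g\rangle_I-\langle g\rangle_{I^*},$$
and let $d_{G_0}=e_{G_0}=0$. By \eqref{sq}, $\|d\|_{T^p_2(\sigma)}\lesssim1$ and $\|e\|_{T^{q'}_2(\omega)}\lesssim1$.

On the tent of a child $I$ of $G$, we have $P_Gf=P_If+d_I$ and $P_Gg=P_Ig+e_I$. Therefore
$$B(P_Gf,P_Gg)=B_G(P_Gf,P_Gg)+\sum_{I:\ I^*=G}B\big(P_If+d_I\one_{\wh I},\,P_Ig+e_I\one_{\wh I}\big).$$
Iterating this identity from the root, we obtain
\begin{equation}\label{dec}
\begin{split}
B(f,g)={}&\sum_GB_G(P_Gf,P_Gg)+\sum_Id_Ie_IB(\one_{\wh I},\one_{\wh I})\\
&+\sum_Id_IB(\one_{\wh I},P_Ig)+\sum_Ie_IB(P_If,\one_{\wh I}).
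\end{split}
\end{equation}
The first sum is $\lesssim\cT$ in modulus by Lemma \ref{off}. By the Cauchy-Schwarz and H\"older inequalities, the modulus of the second is at most
$$\|\{d_I\tau_I\}\|_{L^q(\omega;\ell^2)}\|e\|_{T^{q'}_2(\omega)}\lesssim\cT.$$
The last two sums are symmetric, so it remains to estimate $\Pi=\sum_Id_IB(\one_{\wh I},P_Ig)$.

Apply Proposition \ref{factor} with $\lambda_I=d_I$ and $\gamma_I=\langle f\rangle_I$. By Theorem \ref{mart} and \eqref{test},
\begin{equation}\label{alpha}
\|\{\alpha_F\}_{F\in\cF}\|_{T^p_2(\sigma)}\lesssim1,\qquad
\|\{\alpha_F\tau_F\}_{F\in\cF}\|_{L^q(\omega;\ell^2)}\lesssim\cT.
\end{equation}
Let $u_I=\langle f\rangle_I\one_{\wh{\pi I}}$, so that $u_{G_0}=0$. For $I\ne G_0$, put $F_I=\pi(I^*)$ and
$$a_I=\begin{cases}-d_I,&I\notin\cF,\\ \langle f\rangle_{I^*},&I\in\cF.\end{cases}$$
In the first case $\pi I=F_I$, and in the second $\pi I=I$. In both cases
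$$d_I\one_{\wh I}=u_I-u_{I^*}+a_I\one_{\wh F_I\setminus\wh I}.$$
Since $P_Ig=\sum_{A\subset I}\Delta_Ag$, the differences $u_I-u_{I^*}$ telescope for each $A$, and
$$\Pi=\sum_AB(u_A,\Delta_Ag)+\sum_{I\ne G_0}a_IB\big(\one_{\wh F_I\setminus\wh I},P_Ig\big)=\Pi_1+\Pi_2.$$

Consider $\Pi_1$. For $F\in\cF$ with $\alpha_F>0$, the function
$$g_F=\alpha_F^{-1}\sum_{A:\ \pi A=F}\langle f\rangle_A\,\Delta_Ag$$
vanishes outside $\wh F$. If $\alpha_F=0$, the corresponding terms of $\Pi_1$ vanish and we put $g_F=0$. For every choice of signs, $\sum_F\pm g_F$ is a martingale transform of $g$ with multipliers bounded by one. Theorem \ref{mart} and Khinchine's inequality give $\|\{g_F\}\|_{L^{q'}(\omega;\ell^2)}\lesssim1$. Hence, by \eqref{alpha},
$$|\Pi_1|\le\int\sum_{F\in\cF}\alpha_F\tau_F|g_F|\,d\omega\lesssim\cT.$$

Now consider $\Pi_2$. Fix $F\in\cF$. The intervals $I\in\cF$ with $F_I=F$ are pairwise disjoint and satisfy $|a_I|\le\alpha_F$. The intervals $I\notin\cF$ with $F_I=F$ satisfy $\pi I=F$ and $|a_I|=\alpha_F|\beta_I|$. So at every point of $\Cp$,
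\begin{equation}\label{point}
\sum_{I:\ F_I=F}|a_I|^2\one_{\wh I}\le2\alpha_F^2\one_{\wh F}.
\end{equation}
In particular, $\|a\|_{T^p_2(\sigma)}\lesssim1$. Let $\varphi_I=\cC(\one_{\wh F_I\setminus\wh I}\,\sigma)$. On $\wh I$ we have $|\varphi_I|\le\tau_{F_I}+\tau_I$, and \eqref{point} yields
$$\sum_I|a_I\varphi_I|^2\one_{\wh I}\le4\sum_{F\in\cF}\alpha_F^2\tau_F^2+2\sum_I|a_I|^2\tau_I^2.$$
By \eqref{alpha} and \eqref{test},
\begin{equation}\label{phi}
\|\{a_I\one_{\wh I}\,\varphi_I\}\|_{L^q(\omega;\ell^2)}\lesssim\cT.
\end{equation}
The operators $\Delta_I^k$ are symmetric projections, so
$$\Pi_2=\sum_{k\ge0}\sum_Ia_I\int\Delta_I^k\varphi_I\cdot\Delta_I^kg\,d\omega.$$
Lemma \ref{decay}, followed by Theorem \ref{mart}, \eqref{phi} and \eqref{sq}, gives
$$|\Pi_2|\lesssim\sum_{k\ge0}4^{-k}\,\|\{M(a_I\one_{\wh I}\,\varphi_I)\}\|_{L^q(\omega;\ell^2)}\,\|\{\Delta_I^kg\}\|_{L^{q'}(\omega;\ell^2)}\lesssim\cT.$$
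All four sums in \eqref{dec} have now been estimated.
\end{proof}

Theorem \ref{cauchy} follows from Lemmas \ref{nec} and \ref{lift} together with Theorems \ref{small} and \ref{big}. Lemma \ref{model} then gives Theorem \ref{main}.

\section{Concluding remarks}

\subsection{The Hilbert transform}

For a measure $\nu$ on the line, put
$$H_\eps\nu(x)=\int_{|x-t|>\eps}\frac{d\nu(t)}{x-t}.$$
For $p=q$, the next corollary is the global quadratic testing form of the Hyt\"onen-Vuorinen conjecture (see \cite{HV,SW}), for measures without common point masses. We do not treat common point masses, which are allowed in the $L^2$ theorem of \cite{Hy}.

\begin{coro}
Let $1<p,q<\infty$, and let $\sigma,\omega$ be positive Radon measures on $\R$ with no common point mass. The operators $f\mapsto H_\eps(f\sigma)$ are uniformly bounded from $L^p(\sigma)$ to $L^q(\omega)$ if and only if there is a constant $C$ such that
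\begin{align*}
\|\{\lambda_jH_\eps(\one_{I_j}\sigma)\}\|_{L^q(\omega;\ell^2)}&\le C\,\|\{\lambda_j\one_{I_j}\}\|_{L^p(\sigma;\ell^2)},\\
\|\{\lambda_jH_\eps(\one_{I_j}\omega)\}\|_{L^{p'}(\sigma;\ell^2)}&\le C\,\|\{\lambda_j\one_{I_j}\}\|_{L^{q'}(\omega;\ell^2)}
\end{align*}
for all $\eps>0$, all finite families of bounded intervals $I_j$, open or not, and all scalars $\lambda_j$. The least such $C$ is comparable to the supremum of the operator norms.
\end{coro}

\begin{proof}
Necessity is Theorem \ref{KK}. For sufficiency, let $I=(a,b)$ have positive $\sigma$-measure. Choose $m\in I$ so that $I'=(a,m]$ and $I''=[m,b)$ both carry at least half of $\sigma(I)$. If $\sigma(\{m\})=0$, remove $m$ from both. As there is no common point mass, $\omega$-almost every $x$ lies outside one of $I'$ and $I''$. On that interval the kernel has constant sign, so
$$\rho_I(x)\le2\liminf_{\eps\to0}\big(|H_\eps(\one_{I'}\sigma)(x)|+|H_\eps(\one_{I''}\sigma)(x)|\big).$$
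By Fatou's lemma, \eqref{test} holds with $\rho_I$ in place of $\tau_{I,\eps}$ and with a constant $\lesssim C$. The same is true of the dual inequality.

Let $\mathcal I_k$ consist of the intervals $(2^k\eps n,2^k\eps(n+3))$, $n\in\mathbb Z$. The kernel of $\cC_\eps-H_\eps$ has modulus $\lesssim\eps/(\eps^2+|x-t|^2)$, and each family $\mathcal I_k$ has overlap at most three. Hence
$$|(\cC_\eps-H_\eps)(f\sigma)|\lesssim\sum_{k\ge0}2^{-k}\sum_{I\in\mathcal I_k}\frac{\one_I}{|I|}\int_I|f|\,d\sigma
\lesssim\sum_{k\ge0}2^{-k}\Big(\sum_{I\in\mathcal I_k}\langle|f|\rangle_I^2\,\rho_I^2\Big)^{1/2}.$$
By the previous paragraph and the bounded overlap, $\cC_\eps-H_\eps$ has norm $\lesssim C$. Theorem \ref{KK} and the hypotheses now give $\cT(\sigma,\omega)\lesssim C$. Theorem \ref{cauchy} bounds $\cC_\eps$, and therefore $H_\eps$.
\end{proof}

\subsection{Testing on single intervals}

If $p\le2\le q$, Minkowski's inequality gives
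$$\|\{\lambda_I\tau_{I,\eps}\}\|_{L^q(\omega;\ell^2)}^2\le\sum_I|\lambda_I|^2\|\tau_{I,\eps}\|_{L^q(\omega)}^2,\qquad
\sum_I|\lambda_I|^2\sigma(\wh I)^{2/p}\le\|\lambda\|_{T^p_2(\sigma)}^2.$$
In this range, \eqref{test} is therefore equivalent to $\|\tau_{I,\eps}\|_{L^q(\omega)}\le C\sigma(\wh I)^{1/p}$ for all $I$. For $p=q=2$, Section 5 thus contains a proof of the theorem of \cite{LSSU,La} that uses neither random grids nor energy estimates.

\subsection{The unit disc}

Let $\theta$ be inner in the unit disc, and let $\mu$ be a finite measure on the open disc. The representation $f=P_\theta(\psi(\theta)f)$ and the series in Lemma \ref{model} remain valid there. They reduce the embedding to the boundedness of the operators with kernel $1/(1-z\bar\zeta)$ from $L^p(\sigma_\pm)$ to $L^q(\mu_\pm)$, where $\sigma_\pm$ is now arc length on $E_\pm$. By \eqref{bl} with $w=i$, the Cayley map turns this kernel into a constant multiple of $(z+i)(\bar\zeta-i)\kappa(z,\zeta)$, and \eqref{avg} supplies the regularization. So Theorem \ref{main} holds in the disc, once $\sigma_\pm$ and $\mu_\pm$ are carried to the half-plane and multiplied by $|\zeta+i|^{p'}$ and $|z+i|^q$, respectively.

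\end{document}
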